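# Signs of special values of zeta-functions of regular schemes

Claude

*Autonomous unpublished manuscript*

## §0 Introduction.

This paper concerns the sign of the leading coefficient $\zeta^*(X,r)$, where $X$ is a connected regular scheme of dimension $d$, projective and flat over Spec $\mathbb Z$, and $r$ is an integer. Lichtenbaum [Li] conjectured a formula for this number. His main theorem [Li, Theorem 6.12] says that for $d\le 2$ the formula is compatible with the functional equation, up to sign and powers of 2. For $d>2$ he needs in addition Bloch's conductor formula and a duality conjecture. Flach and Morin [FM] obtained the exact power of 2 for their form of the conjecture. Both papers discard the sign of the special value and the sign of the functional equation.

We will supply the formula with a sign (Conjecture 3.2). Under the hypotheses below we will prove that, in every dimension and at every integer $r$, this sign is compatible with the sign which the local root numbers prescribe for the functional equation (Theorem 8.1). For $d\le2$ no ambiguity then remains.

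As in [Li], we take the meromorphic continuation of $\zeta(X,s)$ for granted when we speak of special values. For odd $d$ we need nothing else. For $d=2$ we assume:

**(F)** *For every abelian variety over a number field and every prime $\ell$, the $\ell$-primary part of the Tate–Shafarevich group is finite.*

This follows from the finiteness conjecture [Li, 2.1.1], taken for all arithmetic surfaces. Indeed, that conjecture makes their Brauer groups finite, hence also the Tate–Shafarevich groups of Jacobians, and every abelian variety is an isogeny factor of a Jacobian. For even $d\ge4$ we assume the conjecture of Bloch and Kato [BK] of which (F) is the case $r=1$:

**(BK)** *For every smooth projective variety $Y$ over a number field $K$, and all $r$ and $\ell$, the Abel–Jacobi map is an isomorphism $CH^r(Y)_0\otimes\mathbb Q_\ell\to H^1_f(K,H^{2r-1}(Y_{\bar K},\mathbb Q_\ell(r)))$.*

The subscript $0$ denotes cycles homologous to zero. For odd $d$ the compatibility of signs will be deduced from a theorem of T. Saito [Sa]. For even $d$ it is equivalent to the parity conjecture for the middle cohomology of the generic fibre. Most of the paper is therefore a proof of the following theorem, which needs no analytic continuation.

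**Theorem 0.1.** *a) Assume* (F). *For every abelian variety $A$ over a number field $K$, the global root number of $A$ is $(-1)^{\operatorname{rank}A(K)}$.*

*b) Assume* (BK). *For every smooth projective variety $Y$ over a number field and every $r$, the global root number of $H^{2r-1}(Y)$ is $(-1)^{\operatorname{rank}CH^r(Y)_0}$. Here the root number is computed from $p$-adic cohomology, for any sufficiently large prime $p\equiv3 \pmod 8$.*

We now compare this with earlier work. Granting finiteness of Tate–Shafarevich groups, part a) was proved for elliptic curves by T. and V. Dokchitser [DD2]. It was proved for semistable principally polarized abelian surfaces, with a condition at 2, by V. Dokchitser and Maistret [DM]. For general Jacobians, [DGKM] gives a local formula for the parity of the rank but does not identify it with the root number. There are unconditional results on Selmer ranks for abelian varieties with a suitable isogeny [CFKS] and for Hilbert modular forms of weight two [N3]. For congruent representations see [MR], [N2], [N3] and, recently, [GJS]. Theorem 0.1 has no restriction on dimension, reduction, polarization or base field.

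We have not been able to work with the hypotheses for $X$ alone: we use them also after base extension, and for auxiliary elliptic curves and CM motives. Avoiding this amounts to the $p$-parity conjecture, which we do not prove. We also add nothing on the absolute value of $\zeta^*(X,r)$ for $d>2$.

The basic idea is that, over a suitable extension of odd degree, any symplectic Galois module over $\mathbb F_p$ is the $p$-torsion of a product of Weil restrictions of elliptic curves. This combines the shape of the Sylow 2-subgroups of symplectic groups [CF] with twisted modular curves, whose use for $p=3,5$ is familiar from the work of Wiles. The theory of Mazur, Rubin and Nekovář transfers parity along this congruence, up to local signs at $p$. Our computation of these signs extends computations in [CFKS] and [N3]. The descent from the extension of odd degree follows [DD1] and [DM, Appendix B], where it is done for semistable abelian varieties. We remove semistability by isolating one place at a time, in the spirit of [De] and [DD2].

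The paper is arranged as follows.

Section 1: Lagrangians and local signs.

Section 2: The representations involved in the proof.

Section 3: The conjecture with signs.

Section 4: The local sign at $p$.

Section 5: Descent from extensions of odd degree.

Section 6: Congruences with elliptic curves.

Section 7: Higher weights.

Section 8: Compatibility of the signs with the functional equation.

Section 9: The case of arithmetic surfaces.

## §1. Lagrangians and local signs.

The letter $p$ denotes an odd prime. Representations have coefficients in a finite extension of $\mathbb Q_p$, with integers $O$, uniformizer $\varpi$ and residue field $\mathbb F$. We enlarge the coefficients whenever convenient. Representations in characteristic zero are de Rham at the places above $p$. The cyclotomic character has Hodge–Tate weight 1, and weights are counted over all embeddings.

A Galois module is *symplectic* if it has an equivariant nondegenerate alternating pairing with values in the Tate twist $(1)$. Its dimension is written $2n$. We put $\bar T=T/\varpi T$ for a lattice $T$, write $\bar V$ for the semisimplified reduction of $V$, and write $V\equiv V'$ if $\bar V\cong\bar V'$.

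In this section $k$ is a non-archimedean local field of characteristic zero. Put $N=[k:\mathbb Q_p]$ if its residue characteristic is $p$, and $N=0$ otherwise. Write $H^i(M)=H^i(k,M)$ and $h^i=\dim H^i$, so that $h^1=h^0+h^2+N\dim M$. We view characters of $G_k$ as characters of $k^\times$. The cyclotomic character then has the value $(-1)^N$ at $-1$.

For Lagrangian subspaces of a nondegenerate quadratic space, put $[L,L']=\dim L/(L\cap L')$ mod 2. It is classical that $[L,L'']=[L,L']+[L',L'']$.

Let $M$ be symplectic over $\mathbb F$. Cup product makes $H^1(M)$ a quadratic space; fix a Lagrangian $\mathcal F$ in it. For a Lagrangian submodule $W\subset M$, let $H^1_{\mathcal F}(W)$ be the inverse image of $\mathcal F$ in $H^1(W)$, and put $\nu(W)=\dim H^1_{\mathcal F}(W)-h^0(W)$.

**Lemma 1.1.** *The sign $a(M,\mathcal F)=(-1)^{\nu(W)}\det W(-1)$ does not depend on $W$.*

Proof. The image $L_W$ of $H^1(W)$ in $H^1(M)$ is Lagrangian by Tate duality, and
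$$\nu(W)=\dim(\mathcal F\cap L_W)+h^0(M/W)-h^0(M).$$
Let $W'$ be a second Lagrangian submodule. Put $W_0=W\cap W'$, $P=W/W_0$ and $P'=W'/W_0$. Then $M_0=W_0^\perp/W_0$ equals $P\oplus P'$, and $P'=P^*(1)$. Thus $\det W(-1)\det W'(-1)=(-1)^{N\dim P}$, and we must show that
$$[L_W,L_{W'}]\equiv N\dim P+h^0(M/W)+h^0(M/W')\pmod 2.\tag{1.1}$$

Negate the form on $M_0$. Then $W_0^\perp$ is Lagrangian in $M\oplus M_0$. So the image of $H^1(W_0^\perp)$ is Lagrangian in $H^1(M)\oplus H^1(M_0)$, and defines an isometry $I^\perp/I\cong I_0^\perp/I_0$. Here $I\subset H^1(M)$ is the image of $H^1(W_0)$, and $I_0\subset H^1(M_0)$ is the image of the connecting map from $H^0(M/W_0^\perp)$. The isometry takes $L_W/I$ to $\tilde L/I_0$, where $\tilde L=(H^1(P)\cap I_0^\perp)+I_0$.

Now $[\tilde L,H^1(P)]$ is the dimension of the projection of $I_0$ to $H^1(P')$. By the sequence $0\to P'\to M/W\to M/W_0^\perp\to0$, this dimension is $h^0(M/W_0^\perp)-h^0(M/W)+h^0(P')$. Add the corresponding expression for $W'$, and add
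$$[H^1(P),H^1(P')]=h^1(P)=N\dim P+h^0(P)+h^0(P').$$
This gives (1.1). ∎

If $W_0$ is a maximal isotropic submodule of $M$, then $W_0^\perp/W_0$ is a sum of pairwise non-isomorphic irreducible symplectic modules. Hence $M$ has a Lagrangian submodule exactly when every irreducible symplectic module occurs in it with even multiplicity. We call a symplectic $V$ *even* if $\bar V$ has this property. For example, $V\oplus V'$ is even if $V\equiv V'$.

**Lemma 1.2.** *A symplectic representation of a compact group has, after enlarging the coefficients, a stable self-dual lattice with semisimple reduction.*

Proof. A stable lattice $T$ which is maximal subject to $T\subset T^\vee$ satisfies $\varpi T^\vee\subset T$, and then $T+\varpi^{1/2}T^\vee$ is self-dual. So let $T$ be self-dual. A composition series of a maximal isotropic submodule of $\bar T$, together with the orthogonals of its terms, is a flag with semisimple graded pieces. Split the flag by an $O$-module decomposition $T=\bigoplus_{|i|\le m}T_i$, where $T_i$ pairs only with $T_{-i}$ and the terms of the flag are the reductions of the $\bigoplus_{i\le j}T_i$. The lattice $\bigoplus\varpi^{i/(2m+1)}T_i$ is stable and self-dual, and its reduction is the associated graded module. ∎

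For a stable lattice $T\subset V$, let $H^1_f(T)$ be the inverse image of $H^1_f(V)$. For stable lattices $T\subset T'$, put
$$\nu(T,T')=\operatorname{length}\operatorname{coker}\iota-\operatorname{length}\ker\iota-\operatorname{length}\big(H^0(T')/H^0(T)\big),$$
where $\iota:H^1_f(T)\to H^1_f(T')$. This is additive in chains. By [BK, §3], $\nu(T,\varpi^{-1}T)=\dim H^1_f(V)-h^0(V)$ is the number of positive Hodge–Tate weights of $V$, taken to be zero if $N=0$. For symplectic $V$ this number is $nN$.

If $T$ is self-dual for some scalar multiple of the pairing, the image $\mathcal F_T$ of $H^1_f(T)$ in $H^1(\bar T)$ is Lagrangian, by the duality of [BK, §3]. For even $V$ put $a(T)=a(\bar T,\mathcal F_T)$. Given $W\subset\bar T$, let $T'\subset\varpi^{-1}T$ be the lattice with $T'/T=W$. Since $T'$ is the fibre product of $\varpi^{-1}T$ and $W$ over $\bar T$, the image of $H^1_f(T')$ in $H^1(W)$ is $H^1_{\mathcal F_T}(W)$. Hence
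$$\nu(W)=\nu(T,T').\tag{1.2}$$

Let $\epsilon(V)=\pm1$ be the root number of the Weil–Deligne representation of $V$, which is given by Fontaine's functor if $N>0$. Put
$$w(V)=\epsilon(V)\,(-1)^{\sum_{h>0}(h-1)},$$
where $h$ runs over the positive Hodge–Tate weights.

**Proposition 1.3.** *a) For even $V$, the sign $a(T)$ depends only on $V$. Denote it by $a(V)$, and put $c(V)=a(V)w(V)$.*

*b) The signs $a,w,c$ are multiplicative in direct sums, and $c(Y\oplus Y^*(1))=1$ for every $Y$. In particular $a(V\oplus V)=c(V\oplus V)=1$ for symplectic $V$.*

*c) Induction from a finite extension $k'/k$ multiplies both $a$ and $w$ by $\eta(-1)^n$, where $\eta=\det\operatorname{Ind}_{k'}^k1$. It therefore preserves $c$.*

*d) If $T\subset V$ and $T'\subset V'$ are self-dual lattices whose reductions are identified by an isometry, then $a(V\oplus V')=(-1)^{[\mathcal F_T,\mathcal F_{T'}]}$.*

Proof. Multiplicativity is clear at the level of lattices. First let $V=Y\oplus Y^*(1)$, and let $T$ be any self-dual lattice in it. Put $Y_0=Y\cap T$ and $T_i=T+\varpi^{-i}Y_0$. Then $T_i$ is self-dual for $\varpi^i$ times the pairing. The modules $W=T_{i+1}/T_i$ and $\varpi^{-1}T_i/T_{i+1}\cong W^*(1)$ are Lagrangian in $\bar T_i$ and $\bar T_{i+1}$ respectively. By (1.2), their invariants $\nu$ add up to $nN$. The product of their determinants at $-1$ is $(-1)^{nN}$. So $a(T_i)=a(T_{i+1})$.

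For large $i$, the lattice $T_i$ is the sum of its intersections with $Y$ and $Y^*(1)$. It follows that
$$a(T)=(-1)^{y}\det Y(-1),\tag{1.3}$$
where $y$ is the number of positive weights of $Y$. If $Y$ is itself symplectic, the right side is 1. Now let $T,T_1$ be two self-dual lattices in an even $V$. Apply (1.3) to $T\oplus T_1\subset V\oplus V$, with the second form negated and $Y$ the diagonal. We get $a(T)a(T_1)=1$, which proves a).

The sign $\epsilon(Y\oplus Y^*(1))$ is the value at $-1$ of the determinant of the Weil–Deligne representation of $Y$. This is $\det Y(-1)\cdot(-1)^{\sum h}$, the sum being over all weights of $Y$. The weights of $Y^*(1)$ are the $1-h$, so $w(Y\oplus Y^*(1))$ is also given by (1.3). This proves b).

For $a$, part c) follows from Shapiro's lemma and the formula for $\det\operatorname{Ind}W$. For $w$, it follows from the identity $\lambda^2=\eta(-1)$ for the Langlands constant.

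For d), take for $W$ the graph of the isometry. Then $H^1_{\mathcal F}(W)=\mathcal F_T\cap\mathcal F_{T'}$, while $\dim\mathcal F_T-h^0(\bar T)=nN$ and $\det W(-1)=(-1)^{nN}$. ∎

## §2. The representations involved in the proof.

### §2.1 Global signs.

Let $K$ be a number field with $r_1+r_2$ infinite places. Let $V$ be a symplectic $p$-adic representation of $G_K$, unramified almost everywhere. Put
$$\operatorname{rk}(K,V)=\dim H^1_f(K,V)-\dim H^0(K,V),$$
$$w(K,V)=(-1)^{n(r_1+r_2)}\prod_{v\nmid\infty}w_v(V),\qquad \delta(K,V)=(-1)^{\operatorname{rk}(K,V)}w(K,V).$$
If $V$ comes from a motive, $w(K,V)$ is the usual global root number: the contribution of the Hodge numbers at infinity has been moved to the places above $p$. The sign $\delta$ is multiplicative in $V$. It is invariant under induction, by Proposition 1.3 c) and the product formula for $\eta$. For a finite Galois set $Z$ we write $V[Z]=V\otimes\mathbb Q_p[Z]$.

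**Theorem 2.1** (Mazur–Rubin, Nekovář). *Let $V$ and $V'$ be symplectic, with $V\equiv V'$.*

*a) Over a number field, $(-1)^{\operatorname{rk}(K,V)+\operatorname{rk}(K,V')}=\prod_{v\nmid\infty}a_v(V\oplus V')$.*

*b) Over a local field of residue characteristic different from $p$, $c(V\oplus V')=1$.*

Proof. Isomorphic semisimple symplectic modules over $\bar{\mathbb F}_p$ are isometric. So Lemma 1.2 gives self-dual lattices with isometric reductions. By Proposition 1.3 d), $a_v(V\oplus V')$ is their arithmetic local constant. In this form a) is [MR, Theorem 1.4] combined with Flach's pairing, as stated in [N1, §1], and b) is the main local theorem of [N2]. ∎

Over a number field, $V\equiv V'$ therefore implies
$$\delta(K,V)\,\delta(K,V')=\prod_{v\mid p}c_v(V\oplus V').\tag{2.1}$$

### §2.2 Families.

**Definition 2.2.** *A family $V$ over $K$ consists of symplectic $\ell$-adic representations $V_\ell$ of the same dimension $2n$, one for each odd prime $\ell$, with the following properties.*

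*i) At all finite places outside a finite set, the Weil–Deligne representation of every $V_\ell$ is unramified with zero monodromy. These places are called good.*

*ii) For each finite extension $F/K$, the parity of $\operatorname{rk}(F,V_\ell)$ is independent of $\ell$.*

A prime number is good if all places above it are good. Families are stable under sums, restriction and induction. Under (F), the Tate modules of an abelian variety form a family. Under (BK), so do the $H^{2r-1}(Y_{\bar K},\mathbb Q_\ell(r))$, with the pairing given by hard Lefschetz.

At a good place $v$, the semisimplified Weil–Deligne representation is the sum of an unramified representation and its Tate dual. Hence
$$\epsilon_v(V_\ell[Z])=\operatorname{sgn}_Z(-1)^n\quad\text{for all }\ell,\tag{2.2}$$
where $\operatorname{sgn}_Z$ is the sign character of $Z$.

### §2.3 Hecke characters.

Fix isomorphisms $\bar{\mathbb Q}_\ell\cong\mathbb C$. Let $E$ be a CM field with maximal real subfield $F$. Let integers $h_\sigma$ be given for the embeddings $\sigma$ of $E$, with $h_\sigma+h_{\bar\sigma}=1$. There is an algebraic Hecke character $\psi$ of $E$ with these weights such that $U_\ell=\operatorname{Ind}_E^F\psi_\ell$ has cyclotomic determinant [BLGGT, §A.2]. We call $U$ a *CM family*, and say that it has *weight two* if all $h_\sigma$ are 0 or 1. Its Weil–Deligne representations are independent of $\ell$.

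If $U$ has weight two, $\psi$ comes from an abelian variety over $E$ with complex multiplication [Sh, Theorem 6]. So $U$ is a family under (F). In general, a Tate twist of $\psi$ is a product of an odd number of characters whose weights form CM types. Thus $\psi_\ell$ is cut out of some $H^{2r-1}(r)$ of a product of abelian varieties, by a projector with coefficients in a number field which does not depend on $\ell$. So $U$ is a family under (BK).

We may twist $\psi$ by any character of finite order which is trivial on the ideles of $F$. Such a character can be given any component of finite order, trivial on $F_u^\times$, at one finite place $u$ of $F$. To see this, take $x\mapsto\xi(x/\bar x)$, where $\xi$ is a finite order Hecke character of $E$ with suitably prescribed components above $u$.

**Lemma 2.3.** *a) Let $k'$ be a quadratic étale algebra over a local field $k$. Let $\theta$ be a mod $p$ character of $k'^\times$ such that $\operatorname{Ind}_{k'}^k\theta$ has cyclotomic determinant. There is a CM extension $E/F$ with a place $u$, the only place of $F$ of its residue characteristic, such that $F_u=k$ and $E_u=k'$. For any weights there is then a CM family with $\bar\psi_p=\theta$ at $u$.*

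*b) If $u\mid p$ and $E/F$ is unramified at $u$, then for any weights $\psi_p$ can be taken crystalline at $u$. This can be combined with a) if $\theta$ agrees on the units with the reduction of a crystalline character of the given weights.*

*c) Every CM family is congruent mod $p$ to one of weight two, with the same $E/F$. If $u\mid p$ and $E/F$ is unramified at $u$, the new character can be taken to be the product of a character crystalline at $u$ and a character of finite order prime to $p$.*

Proof. The fields exist by weak approximation. For a), start from any $\psi$. The character $\theta/\bar\psi_p$ is trivial on $k^\times$, and we twist by a character whose component at $u$ is its Teichmüller lift. For b), first twist away the ramification of the Hecke character $\psi$ at $u$. Under the last hypothesis of b), the twist used in a) is then unramified at $u$. For c), take any $\psi'$ of weight two, crystalline at $u$ if required, and twist it by the Teichmüller lift of the global character $\bar\psi_p/\bar\psi'_p$. ∎

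**Lemma 2.4.** *If $U$ is a CM family of weight two, then $\delta(F',U_p)=1$ for every totally real $F'\supset F$ and every odd $p$. Under* (BK) *this holds for all weights.*

Proof. The restriction of $U$ to $F'$ is again a CM family, so we may take $F'=F$. In weight two, $U$ comes from a Hilbert newform of parallel weight two and trivial character. For such forms and odd $p$, the $p$-parity conjecture $\delta=1$ is proved in [N3].

In general $\delta(F,U_p)$ is independent of $p$, so we may take $p$ totally split in $E$. Choose $U'$ of weight two with $U'_p\equiv U_p$. At the places above $p$, both have the form $Y\oplus Y^*(1)$. Now apply (2.1) and Proposition 1.3 b). ∎

## §3. The conjecture with signs.

Let $X_0=X_{\mathbb Q}$. Let $L_j(s)$ be the $L$-function of $H^j(X_0)$, and $w_j=\pm1$ its global root number. We define the bad local factors by $p$-adic cohomology, for a fixed sufficiently large $p\equiv3\pmod 8$. The choice is immaterial for $d\le2$, and conjecturally always. Write
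$$\zeta(X,s)=Q(s)\prod_jL_j(s)^{(-1)^j}.$$
Then $Q$ is a finite product of factors $(1-\alpha\ell^{-s})^{e(\ell,\alpha)}$, where $\ell$ runs over the bad primes.

**Lemma 3.1** (compare [Bl]). *We have $e(\ell,\alpha)=e(\ell,\ell^d/\alpha)$. If $d$ is odd, then $e(\ell,\ell^{d/2})$ is even.*

Proof. Let $\mathcal X$ be the base change of $X$ to the strict henselization of $\mathbb Z_\ell$, with special fibre $X_s$ and generic fibre $\mathcal U$. Let $x_i(\alpha)$ and $y_i(\alpha)$ be the multiplicities of $\alpha$ as an eigenvalue of Frobenius on $H^i(\mathcal X)=H^i(X_s)$ and on the inertia invariants of $H^i(\bar X_0)$. Then $e(\ell,\alpha)=\sum(-1)^i(y_i(\alpha)-x_i(\alpha))$.

Put $\alpha'=\ell^d/\alpha$, and consider the exact sequence
$$\cdots\to H^i_{X_s}(\mathcal X)\to H^i(\mathcal X)\to H^i(\mathcal U)\to\cdots.$$
By absolute purity and duality, $\alpha$ has multiplicity $x_{2d-i}(\alpha')$ in the first term. By the Hochschild–Serre sequence and Poincaré duality, it has multiplicity $y_i(\alpha)+y_{2d-1-i}(\alpha')$ in the third. The alternating sum gives the first assertion.

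Now take $\alpha=\ell^{d/2}$, and truncate the sequence at the map $H^d_{X_s}(\mathcal X)\to H^d(\mathcal X)$. We find that $e(\ell,\alpha)$ has the parity of the rank of this map on the generalized $\alpha$-eigenspace. This is the rank of the cup product form on that eigenspace, which is alternating when $d$ is odd. ∎

Thus $Q$ has a functional equation under $s\mapsto d-s$, with sign $(-1)^{\operatorname{ord}_{d/2}Q}$. Let $\phi(X,s)=A^{s/2}\zeta(X,s)\Gamma(X,s)$, where $A$ is the conductor and $\Gamma(X,s)$ is Serre's factor, as in [Li]. By hard Lefschetz, $w_j=w_{2d-2-j}$. So the conjectured functional equation, with its sign, reads
$$\phi(X,s)=w(X)\,\phi(X,d-s),\qquad w(X)=(-1)^{\operatorname{ord}_{d/2}Q}\,w_{d-1}.\tag{3.1}$$

For an integer $i$ put
$$b(i)=\dim H^1_f(\mathbb Q,H^{2i-1}(\bar X_0,\mathbb Q_p(i))),\qquad t(i)=\dim H^0(\mathbb Q,H^{2i}(\bar X_0,\mathbb Q_p(i))).$$
The conjectures of Tate, Beilinson and Bloch–Kato predict that the orders of $\phi(X,s)$ and $\zeta(X,s)$ at $s=i$ are respectively
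$$m(i)=\operatorname{ord}_iQ-b(i)-t(i)-t(i-1),\qquad\rho(i)=m(i)-\operatorname{ord}_i\Gamma(X,s).$$
The function $m$ has finite support. By Lemma 3.1 and hard Lefschetz, $m(i)=m(d-i)$.

Let $|\chi(X,r)|$ be the conjectured absolute value of $\zeta^*(X,r)$. It is given up to a power of 2 in [Li], and exactly in the form used in [FM].

**Conjecture 3.2.** *The function $\zeta(X,s)$ has order $\rho(r)$ at $s=r$, and*
$$\zeta^*(X,r)=(-1)^{\sum_{i>r}\rho(i)}\,|\chi(X,r)|.$$

This is the sign one obtains by moving in from $+\infty$, if the real zeros and poles away from the integers have even order, as expected.

## §4. The local sign at $p$.

Let $k$ be a finite extension of $\mathbb Q_p$, with uniformizer $\pi$ and residue field $\kappa$ of order $q=p^f$. Call a symplectic $V$ *tame* if both of the following hold:

- it becomes crystalline, with weights in $\{0,1\}$, over a Galois extension of degree prime to $p$;
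- the Frobenius eigenvalues of its Weil–Deligne representation are Weil numbers of weight $-1$.

An embedding $\bar\kappa\to\bar{\mathbb F}_p$ identifies the tame characters of inertia with $\mathbb Z_{(p)}/\mathbb Z$, the class of $x$ giving the action on $\pi^x$. We represent classes by numbers in $[0,1)$. Since $p$ is odd, the parity of $\lfloor p^jx\rfloor$ is unchanged when the class of $x$ is negated. For the same reason,
$$\lfloor p^jx\rfloor\equiv\sum_{0\le i<j}\lfloor p\{p^ix\}\rfloor\pmod2,\tag{4.1}$$
since the right side is a sum of digits in base $p$. For tame $V$, let $\pm x_1,\dots,\pm x_n$ be the characters of inertia in the Weil–Deligne representation.

**Lemma 4.1** (compare [Bi]). *If $V$ is tame, then $w(V)=(-1)^{\sum_i\lfloor qx_i\rfloor}$.*

Proof. The semisimplified Weil–Deligne representation is a sum of pieces $Y\oplus Y^*(1)$ and irreducible symplectic pieces.

For $Y\oplus Y^*(1)$, the characters $x$ of $Y$ are permuted by multiplication by $q$. The root number is $\det Y(-1)=(-1)^{(q-1)\sum x}$, and $(q-1)\sum x=\sum(qx-\{qx\})=\sum\lfloor qx\rfloor$.

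An irreducible symplectic piece, in the unitary normalization, is induced from a character $\theta\mu$ of the unramified extension of some degree $2m$. Here $\mu$ is unramified quadratic, and $\theta$ is tamely ramified and trivial on the subfield $k_m$ of degree $m$. On inertia, $\theta$ corresponds to a number $x=j/(q^m+1)\ne0$. By the theorem of Fröhlich and Queyrut [FQ], the root number of $\theta$ is its value on a unit of trace zero over $k_m$, namely $(-1)^j$. For an additive character of level zero, the twist by $\mu$ changes the sign, and unramified induction preserves it. The root number is thus $(-1)^{j-1}=(-1)^{\lfloor q^mx\rfloor}$. The pairs of characters are represented by $x,qx,\dots,q^{m-1}x$, so (4.1) finishes the proof. ∎

**Proposition 4.2.** *If $V$ is tame and even, then $c(V)=1$.*

Proof. The representation $V$ becomes crystalline over a field $l=k(\mu_e,\pi^{1/e})$ whose Galois group $G$ has order prime to $p$. Choose a self-dual lattice $T$ and a Lagrangian $W\subset\bar T$, and let $T'$ be as in (1.2). By [Ki], the inclusion $T\subset T'$ comes from an isogeny $\mathcal H\to\mathcal H'$ of $p$-divisible groups over $O_l$, with actions of $O$ and $G$. Let $\mathcal C$ be its kernel, and let $\Omega$ denote cotangent spaces at the origin.

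We first show that
$$\nu(W)=\dim_{\mathbb F}\Omega_{\mathcal C}^G.\tag{4.2}$$
No Frobenius eigenvalue is a root of unity. So $H^0(V)=0$, and the Kummer map identifies $H^1_f(T)$ with $\mathcal H(O_l)^G$ [BK, 3.10]. Let $\mathfrak m$ be the maximal ideal of $O_l$, and put $\Lambda=(\mathfrak m\operatorname{Lie}\mathcal H)^G$. Filtering the formal group by powers of $\mathfrak m$ shows that, for large $j$, the subgroup $\exp(\pi^j\Lambda)$ has index
$$\#\mathcal H^{et}(O_l)^G\cdot\#(\Lambda/\pi^j\Lambda)$$
in $\mathcal H(O_l)^G$. Both factors are invariant under isogeny, the first being given by the determinant of $1-\mathrm{Frob}$ on the inertia invariants of the étale part. Hence $\nu(T,T')$ is the length of $\Lambda'/\Lambda$, where $\Lambda'$ is defined from $\mathcal H'$. The inverse different of $l/k$ is $\pi^{-1}\mathfrak m$. So $\pi^{-1}\mathrm{Tr}_{l/k}$ identifies the $O_k$-dual of $\Lambda$ with $\Omega_{\mathcal H}^G$. Since $\Omega_{\mathcal C}=\Omega_{\mathcal H}/\Omega_{\mathcal H'}$, this proves (4.2).

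Next we use contravariant Breuil–Kisin modules for the uniformizer $\pi^{1/e}$; see [Ki], [La], and [CEGS] for descent data. Write $u$ for the variable and $t=u^e$. We need these standard properties, all compatible with the actions of $O$ and $G$:

- the functor $\mathfrak M$ is exact and takes Cartier duals to dual modules;
- $\mathfrak M/\varphi^*\mathfrak M$ is the cotangent space;
- $(\mathfrak M(\mathcal H)/u)[1/p]$ is $D_{cris}$ of $V^*$ over $l$;
- $\mathfrak M(\mathcal C)[1/u]^G$ is the étale $\varphi$-module of the restriction of $W$ to $k(\pi^{1/p^\infty})$.

Decompose this last module according to the embeddings of $\kappa$ into $\mathbb F$. We get $\bigoplus_{j\in\mathbb Z/f}M_j$, where $M_j$ has dimension $n$ over $\mathbb F((t))$, and $\varphi$ maps $M_{j-1}$ to $M_j$ with $\varphi(t)=t^p$. Diagonalize the action of inertia on $\mathfrak M=\mathfrak M(\mathcal C)$. This gives bases $(e_{ij})_i$ of $M_j$ and numbers $x_{ij}\in[0,1)\cap\frac1e\mathbb Z$ such that $\mathfrak M$ has basis $t^{-x_{ij}}e_{ij}$.

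Then $\mathfrak M^G$ has basis $e_{ij}$, and $(\varphi^*\mathfrak M)^G$ has basis $t^{-\lfloor px_{ij}\rfloor}\varphi(e_{ij})$. Let $m_j$ be the $t$-adic valuation of the determinant of $(\varphi(e_{i,j-1}))_i$ with respect to $(e_{ij})_i$. By (4.2),
$$\nu(W)=\sum_jm_j-\sum_{i,j}\lfloor px_{ij}\rfloor.$$
On inertia, $\det W$ is a product of fundamental characters of level $f$ with exponents $\pm m_j$. Each fundamental character has the value $-1$ at $-1$. So $\det W(-1)=(-1)^{\sum m_j}$, and
$$a(V)=(-1)^{\sum_{i,j}\lfloor px_{ij}\rfloor}.$$

Finally, $\mathcal H$ is self-dual. The subgroup $\mathcal C$ is its own orthogonal in $\mathcal H[\varpi]$, because this holds on the generic fibre. Hence $\mathfrak M(\mathcal H[\varpi])$ is an extension of $\mathfrak M$ by its dual. For each $j$, the $\pm x_{ij}$ are therefore the characters of inertia of $V$, read through the $j$-th embedding. As $j$ varies, these are the multisets $\{\pm p^jx_i\}_i$ with $0\le j<f$. By (4.1) and Lemma 4.1, $a(V)=w(V)$. ∎

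**Proposition 4.3.** *If $B/k$ is an elliptic curve with potentially multiplicative reduction, then $V_pB$ is even and $c(V_pB)=1$.*

Proof. The curve is a Tate curve twisted by a character $\eta$ of order at most 2. Take $W=\mu_p\otimes\eta$. The map $H^1(W)\to H^1(k,B)$ factors through $H^1(k,\bar k^\times\otimes\eta)$, which is killed by 2, so the map is zero. As $\mathcal F_T$ is the Kummer image, $H^1_{\mathcal F}(W)=H^1(W)$ and $\nu(W)=N+h^0(\eta)$. Thus $a=\eta(-1)(-1)^{h^0(\eta)}$. This is $-1$ for split multiplicative reduction and $\eta(-1)$ otherwise, which is the root number of $B$. ∎

## §5. Descent from extensions of odd degree.

In this section we assume (F). Let $V$ be a family over $K$, and let $p>2n+1$ be a good prime.

Let $\ell$ be an odd prime and $\lambda:G_K\to\mathbb F_\ell^\times$ a character. A torsor $Z$ under $\mathbb F_\ell(\lambda)$ is a Galois set with $\ell$ elements and an affine action. Write $Z_0$ for the trivial torsor.

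Torsors can be prescribed at any finite set of places. Indeed, the Tate dual of $\mathbb F_\ell(\lambda)$ is split by an extension of degree prime to $\ell$. By Chebotarev's theorem, its $H^1$ has no nonzero class which vanishes at almost all places. Poitou–Tate duality then gives the assertion.

**Proposition 5.1.** *For every such torsor, $\delta(K,V_p[Z])=\delta(K,V_p[Z_0])$.*

Proof. An affine map of order prime to $\ell$ has a fixed point, so it is conjugate to its linear part. Hence $V_\ell[Z]\equiv V_\ell[Z_0]$. For a torsor $z$ over a completion $K_v$, define
$$\Delta_p(V,z)=a(V_\ell[z]\oplus V_\ell[z_0])\cdot w(V_p[z]\oplus V_p[z_0]).$$
By Definition 2.2 ii), and Theorem 2.1 a) applied at the prime $\ell$,
$$\delta(K,V_p[Z])\,\delta(K,V_p[Z_0])=\prod_{v\nmid\infty}\Delta_p(V,Z_v).\tag{5.1}$$
This holds for any family and any odd $p$.

The sign $\Delta_p$ is 1 if $z$ is trivial. It is multiplicative in $V$, and compatible with induction by Proposition 1.3 c). At a good place it is independent of $p$, by (2.2). At a good place not above $\ell$ it therefore equals $\Delta_\ell$, which is 1 by Theorem 2.1 b).

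We will show that $\Delta_p(V,z)=1$ at every place $v$. We may assume $v\nmid p$: if $v$ is bad this is automatic, and if $v$ is good we can replace $p$ by another large prime.

*Step 1: CM families.* Let $U$ be a CM family of weight two over $F$, and let $u$ be the only place of $F$ of its residue characteristic. We claim that $\Delta_p(U,z)=1$ for every torsor $z$ over $F_u$, under any character.

The root numbers of $U$ do not depend on the prime, so $\Delta_p(U,z)=c(U_\ell[z]\oplus U_\ell[z_0])$. If $u\nmid\ell$, this is 1 by Theorem 2.1 b). Suppose $u\mid\ell$. Since $u$ is odd, the Grunwald–Wang theorem extends the local character to a character $G_F\to\mathbb F_\ell^\times$ which is trivial at the real places. Extend $z$ to a global torsor $Z$. As $\ell$ is odd, $Z$ and $Z_0$ correspond to products of totally real fields. By Lemma 2.4, $\delta(F,U_\ell[Z])=\delta(F,U_\ell[Z_0])=1$. Now (2.1), at the prime $\ell$, proves the claim.

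*Step 2: A local decomposition.* Let $k=K_v$, and let $M$ be the semisimplification of the restriction of $\bar V_p$ to $G_k$. Twist $M$ by the inverse of an unramified square root of the cyclotomic character. We obtain a semisimple representation with an invariant alternating form, whose image $H$ is finite and solvable.

The group $H$ has no nontrivial normal $p$-subgroup. By [HH, Theorem B], an element of order $p$ would have minimal polynomial of degree at least $p-1>2n$. So $p\nmid\#H$, and the representation lifts to a symplectic representation in characteristic zero.

By the induction theorem for symplectic characters [Ma, Part III], the lift is an integral combination of representations induced from two-dimensional ones, each either quaternion or of the form $\theta\oplus\theta^{-1}$. Each of these has trivial determinant and is induced from a character of a quadratic étale algebra. Twist back and apply Lemma 2.3 a). We obtain CM families $U_i$ of weight two, over totally real fields $F_i$ with completions $k_i\supset k$, such that over $k$
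$$V_p\oplus\bigoplus_{i\in I}\operatorname{Ind}_{k_i}^kU_{i,p}\ \equiv\ \bigoplus_{i\in J}\operatorname{Ind}_{k_i}^kU_{i,p}.\tag{5.2}$$

*Step 3: Globalization.* Let $K^h$ be the algebraic closure of $K$ in $k$. Its absolute Galois group is $G_k$. Choose a number field $K\subset K'\subset K^h$ so large that there are extensions $K_i/K'$ containing $F_i$, with $K_i\otimes_{K'}k=k_i$. The two sides of (5.2) then come from families over $K'$, namely
$$\mathcal V=V\oplus\bigoplus_I\operatorname{Ind}_{K_i}^{K'}U_i,\qquad \mathcal V'=\bigoplus_J\operatorname{Ind}_{K_i}^{K'}U_i.$$
Enlarge $K'$ inside $K^h$ until $G_{K'}$ and $G_k$ have the same image on $\bar{\mathcal V}_p\oplus\bar{\mathcal V}'_p$. Then $\mathcal V_p\equiv\mathcal V'_p$ over $K'$.

Let $v'$ be the place given by $K'\subset k$. Choose a torsor $Z$ over $K'$ which is $z$ at $v'$, and is trivial at every other place which divides $\ell p$ or is bad for $\mathcal V$ or $\mathcal V'$. Apply (2.1) to the pairs $(\mathcal V_p[Z],\mathcal V'_p[Z])$ and $(\mathcal V_p[Z_0],\mathcal V'_p[Z_0])$. The right sides are equal, because $Z\cong Z_0$ at every place above $p$. By (5.1), this says that $\Delta_p(\mathcal V,z)=\Delta_p(\mathcal V',z)$. By Step 1, the left side is $\Delta_p(V,z)$ and the right side is 1. ∎

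**Proposition 5.2.** *Suppose that $F/K$ has odd degree, and that $\delta(F',V_p)=1$ for every finite extension $F'/F$. Then $\delta(K,V_p)=1$.*

Proof. Let $L/K$ be the Galois closure of $F/K$. We show by induction on $\#G$ that $\delta(L^G,V_p)=1$ for every subgroup $G$ of $\mathrm{Gal}(L/K)$. A 2-subgroup is conjugate to a subgroup of $\mathrm{Gal}(L/F)$, so we may assume that $G$ is not a 2-group.

The sign $\delta(L^G,V_p[Z])$ defines a homomorphism on virtual permutation characters of $G$. By the inductive hypothesis, it is 1 on every orbit with more than one element. Solomon's theorem [Is, Theorem 8.10] expresses the trivial character as an integral combination of permutation characters on cosets of quasi-elementary subgroups. So we may assume that $G$ is quasi-elementary: $G=C\rtimes P$, with $P$ of prime power order and $C$ cyclic of coprime order.

Such a $G$ acts transitively and affinely on $Z=\mathbb F_\ell$ for some odd prime $\ell$. If $P$ is nontrivial of odd order, use a quotient of $P$ of prime order. Otherwise take $\ell\mid\#C$ and $Z=G/C^\ell P$. The sign attached to $Z$ is 1. The set $Z_0$ has $1$ or $\ell$ fixed points, so its sign is $\delta(L^G,V_p)$. Proposition 5.1, over $L^G$, completes the induction. ∎

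## §6. Congruences with elliptic curves.

**Proposition 6.1.** *Let $p\equiv3\pmod 8$, and let $M$ be a symplectic $\mathbb F_p[G_K]$-module. There exist an extension $F/K$ of odd degree, subfields $F_i$ of a Galois 2-extension of $F$, and elliptic curves $B_i/F_i$, such that over $F$*
$$M\cong\bigoplus_i\operatorname{Ind}_{F_i}^FB_i[p].$$

Proof. The number of unordered orthogonal decompositions of $M$ into nondegenerate planes is
$$\frac{\#Sp_{2n}(\mathbb F_p)}{n!\,(\#Sp_2(\mathbb F_p))^n}=p^{n^2-n}\prod_{i=1}^n\frac{p^{2i}-1}{i\,(p^2-1)}.$$
It is odd, since $\operatorname{ord}_2(p^{2i}-1)=\operatorname{ord}_2(p^2-1)+\operatorname{ord}_2(i)$. A Sylow pro-2 subgroup $P$ of $G_K$ therefore fixes one of these decompositions. So $M=\bigoplus\operatorname{Ind}_{P_i}^PM_i$, where the $P_i$ are open in $P$, and each $M_i$ is a plane with $\Lambda^2M_i=\mu_p$.

Over the fixed field of $P_i$, consider the fine moduli curve of elliptic curves $B$ with a symplectic isomorphism $B[p]\cong M_i$. It is a twist of $Y(p)$. The Néron model of the universal curve defines a Hodge bundle on its compactification. The discriminant is a section of the twelfth power of this bundle. It vanishes to order $p$ at each of the $(p^2-1)/2$ cusps, and nowhere else. So the bundle has degree $p(p^2-1)/24$, which is odd.

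Represent the bundle by a divisor disjoint from the cusps. This divisor contains a closed point of odd degree. The point is rational, because $P_i$ is a pro-2 group. This gives $B_i$. All the data descend to a finite extension $F$ of $K$ inside the fixed field of $P$, and such an extension has odd degree. ∎

We will use the theorem of T. and V. Dokchitser [DD2, Theorem 1.2]. It says that an elliptic curve $B$ over a number field $F$ has root number $(-1)^{\operatorname{rank}B(F)}$, provided that its Tate–Shafarevich group over $F(B[2])$ has finite 2-primary and 3-primary parts.

**Theorem 6.2.** *Assume* (F). *Let $V$ be a family over $K$. Let $p\equiv3\pmod 8$ be a good prime with $p>2n+1$, such that $V_p$ has coefficients in $\mathbb Q_p$ and a stable self-dual $\mathbb Z_p$-lattice. Suppose that for each $v\mid p$ there is a tame representation $V'$ over $K_v$ such that*
$$V'\equiv V_p,\qquad c(V_p\oplus V')=1\ \text{ over every finite extension of }K_v.\tag{6.1}$$
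*Then $\delta(K,V_p)=1$.*

Proof. We may assume $n\ge1$, so that $p>3$. Apply Proposition 6.1 to the reduction of the lattice, and put $B=\prod\operatorname{Res}_{F_i/F}B_i$. Let $F'/F$ be finite. Then $V_p\equiv V_pB$ over $F'$, and $\delta(F',V_pB)=1$ by [DD2]. By (2.1) and Proposition 5.2, it suffices to prove that $c(V_p\oplus V_pB)=1$ over each $p$-adic completion $k$ of $F'$. By (6.1) and Proposition 1.3 b), this sign equals $c(V'\oplus V_pB)$.

Over $k$, the representation $V_pB$ is a sum of Tate modules of elliptic curves, induced from subfields of a Galois 2-extension. The summands with potentially multiplicative reduction are even and have $c=1$, by Propositions 4.3 and 1.3 c). The remaining curves acquire good reduction on adjoining their 3-torsion, hence over a Galois extension of $k$ whose degree has no prime factors other than 2 and 3. The sum of $V'$ and the remaining summands is therefore tame and even. Proposition 4.2 applies to it. ∎

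Proof of Theorem 0.1 a). Take a large prime $p\equiv3\pmod 8$, prime to the degree of a polarization, and such that $A$ has good reduction above $p$. Then $V_pA$ is tame at each $v\mid p$, and (6.1) holds with $V'=V_pA$. Under (F) we have $\operatorname{rk}(K,V_pA)=\operatorname{rank}A(K)$. ∎

## §7. Higher weights.

In this section we assume (BK) and prove Theorem 0.1 b). Viewing $Y$ as a scheme over $\mathbb Q$ replaces its cohomology by an induced representation. So let $V_\ell=H^{2r-1}(Y\times_{\mathbb Q}\bar{\mathbb Q},\mathbb Q_\ell(r))$, a family over $\mathbb Q$. By weights, $H^0(\mathbb Q,V_\ell)=0$. The Hodge–Tate weights lie in $[1-r,r]$.

Take a good prime $p\equiv3\pmod 8$ with $p>2n+1$ and $p>2r+1$, which does not divide the discriminant of the pairing on integral cohomology modulo torsion. By Theorem 6.2, we need only find a tame $V'$ over $\mathbb Q_p$ satisfying (6.1).

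**Lemma 7.1.** *There are CM families $U_i$, attached to extensions $E_i/F_i$ with $E_i$ unramified at $p$ and with $F_i\otimes\mathbb Q_p=k_i$ a field, which have the following property. The prime $p$ is good for $U=\bigoplus\operatorname{Ind}_{F_i}^{\mathbb Q}U_i$, the representation $U_p$ has the same weights as $V_p$, and $U_p\equiv V_p$ over $\mathbb Q_p$.*

Proof. By [FL, Théorème 5.3], each constituent of $\bar V_p$ over $\mathbb Q_p$ is induced from a character $\theta$ of an unramified extension. On inertia, $\theta$ is the reduction of a crystalline character with weights $h_\sigma$, and all the $h_\sigma$ together are the weights of $V_p$. Since $p>2r+1$, the character $\theta$ determines the $h_\sigma$ in the range $[1-r,r]$.

Group the constituents into dual pairs and irreducible symplectic modules. A dual pair has the form $\operatorname{Ind}_k^{\mathbb Q_p}\operatorname{Ind}_{k'}^k\theta$, with $k'=k\times k$, and the inner representation has cyclotomic determinant.

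For an irreducible symplectic module induced from a field $k'$, we have $\theta^\tau=\theta^{-1}(1)$ for an automorphism $\tau$ of $k'$. Irreducibility gives $\tau^2=1$, and $h_{\sigma\tau}=1-h_\sigma$ gives $\tau\ne1$. Let $k$ be the fixed field of $\tau$. Then $\operatorname{Ind}_{k'}^k\theta$ has a symmetric or alternating pairing with values in $\mathbb F(1)$. By Schur's lemma, applied after induction to $\mathbb Q_p$, the pairing is alternating. So the determinant is again cyclotomic. Now apply Lemma 2.3 a) and b) to each piece. ∎

**Lemma 7.2.** *We have $c(V_p\oplus U_p)=1$ over every finite extension $k$ of $\mathbb Q_p$.*

Proof. First let $k=\mathbb Q_p$. The two representations are crystalline with the same weights, so $w(V_p)=w(U_p)$. By Lemma 1.2, choose self-dual lattices with isometric reductions. In the Fontaine–Laffaille range, $H^1_f(T)$ is the group of extensions of filtered modules [BK, Lemma 4.5]. It surjects onto the corresponding group mod $\varpi$. By full faithfulness of the Fontaine–Laffaille functor, $\mathcal F_T$ depends only on $\bar T$. Proposition 1.3 d) gives $a=1$, and so $c=1$.

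For general $k$ we use a second odd prime $\ell\ne p$. Put $\mathcal V=V\oplus U$. Choose a number field $K\subset\mathbb Q_p$ such that $G_K$ and $G_{\mathbb Q_p}$ have the same image on $\bar{\mathcal V}_p$, and the same image on $\bar{\mathcal V}_\ell$. Let $v$ be the resulting place of $K$. Then $V_p\equiv U_p$ over $K$.

Since $\mathcal V_\ell$ is unramified at $p$, the image of $G_K$ on its reduction is cyclic. Hence $\mathcal V_\ell\equiv R\oplus R^*(1)$ over $K$, where $R$ is a sum of characters of finite order. We have
$$\delta(K,R\oplus R^*(1))=1\quad\text{for every Artin representation }R.\tag{7.1}$$
Indeed, by Dirichlet's unit theorem, $\operatorname{rk}(K,R\oplus R^*(1))$ has the parity of $\sum_{u\mid\infty}\dim R^{G_u}$. The root number is $(-1)^{(r_1+r_2)\dim R}\prod_{u\nmid\infty}\det R_u(-1)$, and the product formula shows that the two signs agree.

By weak approximation on polynomials, there is a $G_K$-set $Z$ with $[k:\mathbb Q_p]$ elements which corresponds to $k$ at $v$, and has trivial action at all other places which are bad or divide $p\ell$. Let $Z_0$ be the same set with trivial action. Consider the signs
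$$D_p=\delta(K,\mathcal V_p[Z])\,\delta(K,\mathcal V_p[Z_0]),\qquad D_\ell=\delta(K,\mathcal V_\ell[Z])\,\delta(K,\mathcal V_\ell[Z_0]).$$

They are equal. The ranks have the same parity by Definition 2.2. The root numbers cancel at the bad places, the Hodge–Tate contributions cancel because $\#Z=\#Z_0$, and at the good places we can use (2.2).

By (2.1) for $V_p\equiv U_p$, Proposition 1.3 c), and the case $k=\mathbb Q_p$, the sign $D_p$ is $c(V_p\oplus U_p)$ computed over $k$. On the other hand, $Z\cong Z_0$ at every place above $\ell$. By (2.1) at the prime $\ell$, the sign $D_\ell$ is therefore unchanged when $\mathcal V_\ell$ is replaced by $R\oplus R^*(1)$. So $D_\ell=1$ by (7.1). ∎

Proof of Theorem 0.1 b). For each $i$, choose a CM family $U_i'$ of weight two with $U'_{i,p}\equiv U_{i,p}$ over $F_i$, as in Lemma 2.3 c). Put $V'=\bigoplus\operatorname{Ind}_{k_i}^{\mathbb Q_p}U'_{i,p}$. The algebras $E_i\otimes\mathbb Q_p$ are unramified, of degree at most $2n<p$. So $V'$ is tame, and $V'\equiv V_p$.

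Given a finite extension $k/k_i$, choose a totally real $F\supset F_i$ with $F\otimes\mathbb Q_p=k$. By (2.1) and Lemma 2.4, over $k$ we have
$$c(U_{i,p}\oplus U'_{i,p})=\delta(F,U_{i,p})\,\delta(F,U'_{i,p})=1.$$
Mackey's formula and Proposition 1.3 c) now give $c(U_p\oplus V')=1$ over every finite extension of $\mathbb Q_p$. Multiplying by the identity of Lemma 7.2, we obtain (6.1). ∎

## §8. Compatibility of the signs with the functional equation.

**Theorem 8.1.** *Let $X$ be connected and regular of dimension $d$, projective and flat over Spec $\mathbb Z$. Assume* (F) *if $d=2$, and* (BK) *if $d$ is even and at least 4.*

*a) We have $w(X)=(-1)^{\sum_im(i)}$.*

*b) Suppose that the functional equation* (3.1) *holds. For every integer $r$, the order and sign in Conjecture 3.2 are correct at $r$ if and only if they are correct at $d-r$.*

*c) Suppose moreover that $d\le2$, and that the hypotheses under which $|\chi(X,r)|$ is defined hold. Then Conjecture 3.2 at $r$ is equivalent to Conjecture 3.2 at $d-r$. This holds up to a factor $2^j$, $j\in\mathbb Z$, for the formula of* [Li], *and exactly for that of* [FM].

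Proof. a) We use $m(i)=m(d-i)$. If $d$ is odd, $\sum m(i)$ is even. Also $\operatorname{ord}_{d/2}Q$ is even, by Lemma 3.1. Saito's theorem [Sa] says that the root number of the cohomology of a smooth projective variety in even degree is 1. So $w_{d-1}=1$ and $w(X)=1$.

If $d$ is even, then $t(d/2)=t(d/2-1)$ by hard Lefschetz, and so
$$\sum_im(i)\equiv m(d/2)\equiv\operatorname{ord}_{d/2}Q+b(d/2)\pmod 2.$$
By (3.1), assertion a) is equivalent to $w_{d-1}=(-1)^{b(d/2)}$. This is Theorem 0.1 a) for the Jacobian when $d=2$, and Theorem 0.1 b) when $d\ge4$.

b) The function $\Gamma(X,s)$ is real on the real axis and positive for large $s$, and its zeros and poles are at integers. So its leading coefficient at $r$ has sign $(-1)^{\sum_{i>r}\operatorname{ord}_i\Gamma}$. The assertion on order and sign at $r$ therefore says that $\phi(X,s)$ has order $m(r)$ there, with leading coefficient of sign
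$$S(r)=(-1)^{\sum_{i>r}m(i)}.$$
By (3.1), the orders of $\phi$ at $r$ and $d-r$ agree. If they equal $m(r)$, then
$$\phi^*(X,r)=w(X)\,(-1)^{m(r)}\,\phi^*(X,d-r).$$
So the two predicted signs are compatible exactly when $w(X)=S(r)S(d-r)(-1)^{m(r)}$. Since $S(d-r)=(-1)^{\sum_{i<r}m(i)}$, this is a).

c) The absolute values are compatible by [Li, Theorem 6.12] and by the main theorem of [FM] respectively. Combine this with b). ∎

For $d>2$, part c) holds in the same way whenever the hypotheses of [Li] or [FM] for the absolute values are satisfied. The proof also shows that, for even $d$, compatibility of the signs at a single integer $r$ already implies the parity conjecture for $H^{d-1}(X_0)$.

## §9. The case of arithmetic surfaces.

Let $d=2$, so that the generic fibre is a curve over a number field $K$, with Jacobian $J$. Assume (F). If the fibre at $v$ has $n_v$ irreducible components, then $\operatorname{ord}_1Q=-\sum(n_v-1)$. The Shioda–Tate formula gives $\operatorname{rank}\operatorname{Pic}X=1+\operatorname{rank}J(K)+\sum(n_v-1)$. Also $t(0)=t(1)=1$, and $\Gamma(X,s)$ has a pole of order $r_1+r_2$ at $s=1$. Hence
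$$\rho(1)=\operatorname{rank}O_K^\times-\operatorname{rank}\operatorname{Pic}X,\qquad\rho(2)=-1,\qquad\rho(i)=0\ \text{ for } i>2.$$

At $r=1$, Conjecture 3.2 says that $\zeta^*(X,1)$ is negative. This corresponds to the positivity of the leading coefficient in the conjecture of Birch and Swinnerton-Dyer.

For $r\ge2$ the predicted order and sign are correct, by the Euler product and the simple pole of $\zeta_K(s-1)$. Theorem 8.1 therefore has the following consequence.

**Corollary 9.1.** *Let $X$ be an arithmetic surface, and assume* (F) *and the functional equation* (3.1). *Then the sign in Conjecture 3.2 is correct for every $r\le0$. In particular, the sign of $\zeta^*(X,0)$ is*
$$(-1)^{1+\operatorname{rank}O_K^\times+\operatorname{rank}\operatorname{Pic}X}.$$
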